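\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{center}
{\Large\bf Almost periodicity of finite-energy solutions\\[0.2cm] of the good Boussinesq equation on the circle}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}

{\bf Abstract.} We study real, spatially periodic solutions of the good Boussinesq equation in the energy space. We prove that a bounded solution which returns weakly to its initial state is almost periodic in time, in the energy norm. We also obtain global existence and almost periodicity for two explicit classes of initial data. The first is the whole range of the Miura transformation, with no restriction on the size of the data. The second is a neighborhood of each constant state below the threshold of linear instability. The proofs compare two isospectral solutions by means of the matrix of spectral mappings of the third-order Lax operator. Contour integration gives a linear equation whose kernel is small uniformly in time. Neither self-adjointness nor action-angle variables are used.

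\section{Introduction}

We consider the good Boussinesq (nonlinear string) equation
\begin{equation}\label{gb}
u_{TT}-u_{XX}+u_{XXXX}+(u^2)_{XX}=0,\qquad u(X+\ell,T)=u(X,T)\in\mathbb R.
\end{equation}
The mean of $u$ is an affine function of $T$. Recurrence is therefore possible only if $u_T$ has zero mean, which we assume. After the substitution $X=\ell x$, $T=\ell^2t/\sqrt3$, $p=\ell^2(2u-1)/8$, equation \eqref{gb} becomes the system
\begin{equation}\label{B}
p_t=q_x,\qquad q_t=-\tfrac13\,(p_{xx}+4p^2)_x,\qquad x\in\mathbb T=\mathbb R/\mathbb Z.
\end{equation}
This system is the Lax equation $L_t=[\partial_x^2+\frac43p,\,L]$ for the operator
\begin{equation}\label{L}
Ly=y'''+(py)'+py'+qy.
\end{equation}
Our aim is to prove almost periodicity in time for solutions of \eqref{B} of finite energy.

\subsection{Historical background}

All real periodic solutions of the Korteweg--de Vries equation are almost periodic in time. This was proved by McKean and Trubowitz \cite{MT} for smooth data and extended by Kappeler and Topalov \cite{KT} to $H^{-1}$. G\'erard and Kappeler \cite{GK} obtained the analogous theorem for the Benjamin--Ono equation. In both cases, the Lax operator is self-adjoint.

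Zakharov \cite{Zak} found the Lax pair of the nonlinear string equation and proposed its integrability as an explanation of the Fermi--Pasta--Ulam recurrence. The operator \eqref{L} is real and of odd order, so it is not self-adjoint. Moreover, solutions can blow up in finite time \cite{KL}, so some restriction on the data is necessary. Well-posedness was studied in \cite{BS,FG96,Kish}. Inverse scattering on the line for Boussinesq equations was developed in \cite{DTT,CL}.

The work closest to ours is that of McKean \cite{McK}. For smooth periodic coefficients close to zero, he studied the three-sheeted spectral curve of \eqref{L} and the divisor given by a three-point boundary value problem, and he described the flow in these terms. Badanin and Korotyaev \cite{BK} returned to this program and studied the inverse problem for small non-smooth coefficients. The three-point inverse problem is also the subject of the recent paper \cite{B26}. For the related periodic theory of the KP-II equation, see Krichever \cite{Kr}. We claim no priority for small smooth data. To the best of our knowledge, almost periodicity has not been proved in the energy space, nor for a class of large data beyond special families such as finite-gap solutions.

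Our tool comes from inverse spectral theory. Developing Yurko's method of spectral mappings \cite{Yur}, Bondarenko \cite{B22} compared two non-self-adjoint operators of higher order through the quotient $\Phi\tilde\Phi^{-1}$ of their fundamental matrices. By contour integration, she reduced the reconstruction of the coefficients to a linear equation in a space of bounded sequences. Its kernel is bounded by $C\xi_l/(|l-l_0|+1)$ with $\{\xi_l\}\in l_2$. We apply this idea to two \emph{moving} operators with the same spectral curve, and we find that the kernel admits such a bound uniformly in time.

\subsection{Problem statement and methods}

The energy space of \eqref{B} is the real space $\HH=H^1(\mathbb T)\times L_2(\mathbb T)$. For $a=(p,q)\in\HH$, we denote by $a(t)$ the solution with $a(0)=a$. A solution defined on $\mathbb R$ is \textit{almost periodic} if, for each $\eps>0$, the set of $\tau$ with $\sup_t\|a(t+\tau)-a(t)\|_\HH<\eps$ meets every interval of some fixed length.

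\begin{prob}
Determine which solutions of \eqref{B} in $\HH$ are almost periodic.
\end{prob}

The first theorem gives a necessary and sufficient condition.

\begin{thm}\label{thm:rec}
A solution $a(t)$, $t\in\mathbb R$, is almost periodic if and only if it is bounded in $\HH$ and $a(t_\nu)\to a(0)$ weakly for some sequence with $|t_\nu|\to\infty$.
\end{thm}

The other two theorems give conditions on the initial data alone.

\begin{df}
The set $\mathcal M$ consists of all $(p,q)\in\HH$ such that
\begin{equation}\label{miura}
L-\la_0=(\partial_x-v_3)(\partial_x-v_2)(\partial_x-v_1)
\end{equation}
for some $\la_0\in\mathbb R$ and real functions $v_k\in H^2(\mathbb T)$ with $v_1+v_2+v_3=0$.
\end{df}

Thus, $\mathcal M$ is the range of the Miura transformation of Fordy and Gibbons \cite{FG}. Every choice of $\la_0$ and of such $v_k$ gives a point of $\mathcal M$, and
\begin{equation}\label{pv}
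4p=2(v_3-v_1)'-v_1^2-v_2^2-v_3^2.
\end{equation}

\begin{thm}\label{thm:miura}
For every $a\in\mathcal M$, the solution $a(t)$ is global and almost periodic.
\end{thm}

\begin{thm}\label{thm:const}
Let $p_0<\pi^2/2$ and $q_0$ be real constants. For every $a$ in some neighborhood of $(p_0,q_0)$ in $\HH$, the solution $a(t)$ is global and almost periodic.
\end{thm}

For $p_0>\pi^2/2$, the linearization of \eqref{B} has exponentially growing solutions. McKean's setting corresponds to $p_0=0$. The state $u=0$ corresponds to $p_0=-\ell^2/8$. Hence, for every period, all solutions of \eqref{gb} with small data $(u,u_T)\in H^1\times H^{-1}$ and zero mean of $u_T$ are almost periodic. By \eqref{pv}, the set $\mathcal M$ contains data of arbitrarily large norm for which $u$ has zero mean. In addition, for \emph{every} $(p,q)\in\HH$, it contains $(p-c,q)$ for all sufficiently large constants $c$ (Remark~\ref{rem:large}).

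Let us outline the method. Take two solutions whose monodromy matrices $M(\la)$ and $\tilde M(\la)$ at $t=0$ have the same eigenvalues. We construct a piecewise holomorphic matrix $S(\la)$ with $MS=S\tilde M$ and form \textit{the matrix of spectral mappings}
$$
\mathcal P(x,t,\la)=\Phi(x,t,\la)\,S(\la)\,\tilde\Phi(x,t,\la)^{-1},
$$
where $\Phi$ and $\tilde\Phi$ solve both equations of the respective Lax pairs. The jumps of $S$ commute with $\tilde M$. Consequently, the jumps of $\mathcal P$ depend on time only through spectral projections, which stay bounded. It follows that two such solutions which start close to each other remain close forever.

Section~\ref{sec:prelim} collects properties of the flow and of the monodromy matrix. In Section~\ref{sec:main}, we derive the main equation and the stability theorem. The three theorems above are deduced in Section~\ref{sec:ap}, and Section~\ref{sec:concl} discusses their scope.

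\section{Preliminaries}\label{sec:prelim}

We use the following \textbf{notation}.

\begin{enumerate}
\item For $a,\tilde a\in\HH$, put $d(a,\tilde a)=\|p-\tilde p\|_{C(\mathbb T)}+\|q-\tilde q\|_{H^{-1}}$. On bounded sets, $d$ metrizes the weak topology of $\HH$. A tilde marks objects related to a second point of $\HH$.
\item $\om=e^{2\pi i/3}$ and $\la=\rho^3$. We take $|\arg\rho|\le\pi/6$ if $\operatorname{Re}\la\ge0$, and $|\arg(-\rho)|<\pi/6$ otherwise.
\item $\Theta=\diag(1,\rho,\rho^2)$. For a matrix $A$ and a row $f$, put $|A|_\la=|\Theta^{-1}A\Theta|$ and $|f|_\la=|f\Theta|$. The first row of the unit matrix $I$ is $e_1^T$.
\item $\rho_j=2\pi j/\sqrt3$ and $D_j(r)=\{\rho^3:|\rho-\rho_j|<r\}$ for $j\in\mathbb Z\setminus\{0\}$.
\item $J=\left[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right]$. A holomorphic matrix function is called \textit{real} if its values on the real axis are real.
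\item A square matrix is \textit{cyclic} if each of its eigenvalues has only one Jordan block.
\end{enumerate}

\subsection{The flow and the Lax pair}

\begin{lem}\label{lem:flow}
(i) The Cauchy problem for \eqref{B} is locally well posed in $\HH$. Smooth data give smooth solutions, and a solution continues as long as its norm is bounded. The quantities $\int p$, $\int q$, and
$$
E(a)=\int_0^1\left(q^2+\tfrac13p_x^2-\tfrac89p^3\right)dx
$$
are conserved.

(ii) Suppose that $\sup_{\nu,t}\|a_\nu(t)\|_\HH<\infty$ and $d(a_\nu,a)\to0$. Then $a(t)$ is global, and $d(a_\nu(t),a(t))\to0$ locally uniformly in $t$.
\end{lem}

\begin{proof}
The linear part of \eqref{B} generates a strongly continuous group on $H^{k+1}\times H^k$, $k\ge0$. The nonlinearity $(0,-\frac43(p^2)_x)$ is a continuous quadratic map of this space, with norm at most $C\|p\|_{H^1}\|p\|_{H^{k+1}}$. So the standard contraction argument applies. The conservation laws are checked for smooth solutions and extend by continuity.

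In (ii), the time derivatives are bounded in $H^{-1}\times H^{-2}$. Hence any subsequence has a further subsequence converging in the metric $d$, locally uniformly in $t$. Along it, $(p_\nu^2)_x$ converges weakly in $L_2$. The limit satisfies Duhamel's formula, and so equals $a(t)$ by uniqueness.
\end{proof}

For $Y=(y,\,y',\,y''+py)^T$, the equation $Ly=\la y$ takes the form
\begin{equation}\label{sys}
Y'=\begin{bmatrix}0&1&0\\-p&0&1\\\la-q&-p&0\end{bmatrix}Y.
\end{equation}
Let $\mathcal C_a(x,\la)$ be the fundamental matrix of \eqref{sys} with $\mathcal C_a(0,\la)=I$. It is entire in $\la$. By the Arzel\`a--Ascoli theorem, it depends continuously on $a$ in the metric $d$ on bounded sets, locally uniformly in $(x,\la)$. Define the monodromy matrices
$$
M_a(x,\la)=\mathcal C_a(x+1,\la)\,\mathcal C_a(x,\la)^{-1},\qquad M_a(\la)=M_a(0,\la).
$$
Their eigenvalues are called \textit{multipliers}.

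\begin{lem}\label{lem:Phi}
For each solution $a(t)$, there is a continuous matrix function $\Phi(x,t,\la)$, entire in $\la$, with $\Phi(0,0,\la)=I$ and $\det\Phi=1$, which solves \eqref{sys} with the coefficients $a(t)$. Its first row $\phi$ satisfies $\phi_t=\phi_{xx}+\frac43p\phi$, and
\begin{equation}\label{conj}
M_{a(t)}(x,\la)=\Phi(x,t,\la)\,M_a(\la)\,\Phi(x,t,\la)^{-1}.
\end{equation}
\end{lem}

\begin{proof}
For smooth solutions, the Lax equation says that \eqref{sys} is compatible with $y_t=y_{xx}+\frac43py$. The latter can be written as $Y_t=BY$, where $B$ is traceless, periodic in $x$, and polynomial in $\la$. Let $\Phi$ be the joint fundamental matrix. Periodicity gives $\Phi(x+1,t,\la)=\Phi(x,t,\la)M_a(\la)$, which is \eqref{conj}.

In general, approximate $a$ in $\HH$ by smooth data and write $\Phi=\mathcal C_{a(t)}G(t,\la)$ for the approximations. Let $c$ be the first row of $\mathcal C_{a(t)}$. Near a given point $(t,\la)$, choose a column $\chi$ of three functions in $C_0^\infty(0,1)$ so that $K=\int\chi c\,dx$ is invertible for the limit solution. Then
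$$
(KG)_t=K_1K^{-1}(KG),\qquad K_1=\int\left(\chi''+\tfrac43p\chi\right)c\,dx.
$$
The matrices $K$ and $K_1$ converge uniformly under the approximation. A finite covering shows that $G$ converges locally uniformly in $(t,\la)$. All the assertions pass to the limit, because $\phi_{xx}$ is expressed through $p$ and the entries of $\Phi$.
\end{proof}

\begin{df}
Two points $a,b\in\HH$ are \textit{isospectral} if $M_a(\la)$ and $M_b(\la)$ have the same characteristic polynomial for all $\la$. They are \textit{similar} if, near each point of $\mathbb C$, there is an invertible holomorphic matrix $S(\la)$ with $M_aS=SM_b$. The \textit{hull} of a bounded global solution is the weak closure of its orbit.
\end{df}

By \eqref{conj}, all points of an orbit are similar. By Lemma~\ref{lem:flow}, a hull is $d$-compact and invariant under the flow. Its points are isospectral and have the same value of $\int p$.

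\subsection{The monodromy matrix for large $\la$}

Put $h_k=(1,\om^k,\om^{2k})^T$, $k=0,1,2$. For $p=q=0$, the matrix in \eqref{sys} has eigenvectors $\Theta h_k$ with eigenvalues $\rho\om^k$. Denote the corresponding spectral projections by $\Pi_k^0$, and put $U^0=\Theta\,[h_0,\operatorname{Re}h_1,\operatorname{Im}h_1]$.

\begin{lem}\label{lem:as}
For each bounded subset of $\HH$, there is $n_0$ such that the following assertions hold uniformly in $a$ from this subset and in $x\in\mathbb R$.

(i) On the set $\mathcal E=\{|\rho|\ge\rho_{n_0}\}\setminus\bigcup_{|j|\ge n_0}D_j(\frac12)$, the multipliers $\mu_k=\exp(\rho\om^k+O(\rho^{-1}))$, $k=0,1,2$, are distinct. The first components $\psi_k$ of the corresponding Floquet solutions $Y_k$ have no zeros. These solutions and the spectral projections $\Pi_k(x,\la)$ of $M_a(x,\la)$ satisfy
\begin{equation}\label{as}
Y_k=\psi_k\,\Theta\,(h_k+O(\rho^{-2})),\qquad |\Pi_k-\Pi_k^0|_\la\le C|\rho|^{-2}.
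\end{equation}

(ii) For $|j|\ge n_0$, there is a real holomorphic matrix $U=U^0(I+O(\rho^{-2}))$ in $D_j(\frac32)$ such that $U^{-1}M_aU=\mu_0\oplus m$, where the $2\times2$ block is
\begin{equation}\label{block}
m(\la)=e^{-\rho/2}\Bigl(\exp\bigl(\tfrac{\sqrt3}2\rho J\bigr)+O(j^{-1})\Bigr).
\end{equation}
\end{lem}

\begin{proof}
The substitution $Y=\Theta[h_0,h_1,h_2]Z$ turns the matrix in \eqref{sys} into
$$
\rho\diag(\om^k)+\rho^{-1}pA_1+\rho^{-2}qA_2,
$$
with constant matrices $A_1$ and $A_2$. Choose $A_3$ so that $A_1+[\diag(\om^k),A_3]$ is diagonal, and put $Z=(I+\rho^{-2}pA_3)W$. Since $p\in H^1$, we obtain
$$
W'=\bigl(\diag(d_k)+\rho^{-2}R\bigr)W,\qquad d_k=\rho\om^k+O(\rho^{-1}),\qquad \|R\|_{L_1(\mathbb T)}\le C,
$$
with periodic coefficients. Fix $k$. The ratios $w_l=W_l/W_k$, with $w_k=1$, satisfy
\begin{equation}\label{ric}
w_l'-(d_l-d_k)w_l=\rho^{-2}\bigl((Rw)_l-w_l(Rw)_k\bigr),\qquad l\ne k.
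\end{equation}
On $\mathcal E$, the numbers $\int_0^1(d_l-d_k)$ stay away from $2\pi i\mathbb Z$. So the periodic Green function of the left-hand side is uniformly bounded. The contraction principle gives a periodic solution $w_l=O(\rho^{-2})$, which proves (i).

We have $|\operatorname{Re}\rho(1-\om^{\pm1})|\ge c|\rho|$. Hence, for $k=0$, the same argument works throughout $D_j(\frac32)$, and it applies to the adjoint system too. Thus $\Pi_0$ satisfies \eqref{as} there. The invariant plane $\ker\Pi_0(x,\la)$ is given by an equation $W_0=O(\rho^{-2})W_1+O(\rho^{-2})W_2$ with periodic coefficients. On this plane, $(W_1,W_2)$ solves a system whose matrix differs from $\diag(\rho\om,\rho\om^2)$ by $O(\rho^{-1})$ in $L_1$. Since $\operatorname{Im}\rho$ is bounded, Gronwall's lemma gives its monodromy matrix with relative error $O(j^{-1})$. In particular, $\mu_0$ is simple and has a different modulus from the other multipliers, so $\Pi_0$ is holomorphic and real. Now \eqref{block} holds with
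\begin{equation}\label{U}
U=\bigl(\Pi_0\Pi_0^0+(I-\Pi_0)(I-\Pi_0^0)\bigr)U^0,\qquad \Pi_0=\Pi_0(0,\la).\qedhere
\end{equation}
\end{proof}

\section{Main equation}\label{sec:main}

Throughout this section, $\mathcal X$ is the hull of a bounded solution and $b,\tilde b\in\mathcal X$. We write $M=M_b(\la)$ and $\tilde M=M_{\tilde b}(\la)$. Spectral projections without arguments refer to $x=t=0$. We call $S$ an \textit{intertwining matrix} if $MS=S\tilde M$.

\subsection{Intertwining matrices in discs}

The first lemma handles a spectral gap that may be arbitrarily short, or closed. It is here that we need real coefficients.

\begin{lem}\label{lem:2}
Let $f$ be real and holomorphic near the disc $|z|\le r$, and let its only zero in this disc be a simple zero at $z=0$. There are $\eps_0,C>0$ with the following property. Let $N$ and $\tilde N$ be real, traceless, holomorphic $2\times2$ matrices near the disc such that
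$$
\det N\equiv\det\tilde N,\qquad |N-fJ|\le\eps,\qquad |\tilde N-fJ|\le\eps,\qquad \eps\le\eps_0.
$$
Then there are a holomorphic matrix $T$ and a number $\theta\in\mathbb R$ such that $NT=T\tilde N$ and $|T-e^{\theta J}|\le C\eps$ in the disc.
\end{lem}

\begin{proof}
Write $N=\beta J+\left[\begin{smallmatrix}\sigma_1&\sigma_2\\\sigma_2&-\sigma_1\end{smallmatrix}\right]$, so that $\det N=\beta^2-\sigma_1^2-\sigma_2^2=f^2+O(\eps)$. This function has a unique critical point $z_0$ near zero. It is real, $z_0=O(\eps)$, and it is the same for $N$ and $\tilde N$. At $z_0$, we have $\beta\beta'=\sigma_1\sigma_1'+\sigma_2\sigma_2'$, where $\beta'=f'(0)+O(\eps)$ and $\sigma_k'=O(\eps)$. Therefore
\begin{equation}\label{beta}
|\beta|\le C\eps\,(\sigma_1^2+\sigma_2^2)^{1/2}\quad\text{at } z_0,
\end{equation}
and the same holds for $\tilde N$.

We claim that $N(z_0)Q+Q\tilde N(z_0)=0$ for a constant matrix $Q=Q_0+O(\eps)$, where $Q_0$ is a rotation. If $\det N(z_0)=0$, then \eqref{beta} gives $N(z_0)=\tilde N(z_0)=0$, and we take $Q=I$. Otherwise, $\det N(z_0)=-\gamma^2<0$. By \eqref{beta}, the involutions $I_1=N(z_0)/\gamma$ and $I_2=-\tilde N(z_0)/\gamma$ lie within $O(\eps)$ of orthogonal reflections. So $I_1Q_0=Q_0I_2+O(\eps)$ for some rotation $Q_0$, and $Q=\frac12(Q_0+I_1Q_0I_2)$ has the required properties.

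Now the matrix
$$
T(z)=\frac{z}{2f(z)(z-z_0)}\,\bigl(N(z)Q+Q\tilde N(z)\bigr)
$$
is holomorphic. Since $N^2=\tilde N^2$ is scalar, $NT=T\tilde N$. On the circle $|z|=r$, we have $T=JQ_0+O(\eps)$, and the maximum principle completes the proof.
\end{proof}

Apply this lemma to the traceless parts of $e^{\rho/2}m$ and $e^{\rho/2}\tilde m$ from \eqref{block}, with $z=\rho-\rho_j$, $r=1$, and $f=(-1)^j\sin(\sqrt3z/2)$. Put $S_j=U(1\oplus T)\tilde U^{-1}$. After increasing $n_0$, we obtain, for all $b,\tilde b\in\mathcal X$ and $|j|\ge n_0$, an invertible holomorphic intertwining matrix on $\overline{D_j(1)}$ with
\begin{equation}\label{Sj}
|S_j-K_j|_\la\le C|j|^{-1},\qquad K_j=\Pi_0^0+e^{i\theta_j}\Pi_1^0+e^{-i\theta_j}\Pi_2^0,\qquad\theta_j\in\mathbb R.
\end{equation}
The angles $\theta_j$ need not be small, even if $\tilde b$ is close to $b$.

Next we treat bounded $\la$. For $n\ge n_0$, put
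$$
D_0=\{|\rho|<\rho_n+\tfrac32\},\qquad D_0'=\{|\rho|<\rho_n+2\}.
$$
Let $w(\la)$ be the monic polynomial whose zeros are those of the discriminant $\prod_{k<l}(\mu_k-\mu_l)^2$ in $D_0'$, with multiplicities. It is the same for all points of $\mathcal X$. Consider the linear map
$$
\mathcal A_{b,\tilde b}\colon S\mapsto MS-S\tilde M
$$
on the finite-dimensional space of $3\times3$ matrix polynomials modulo $w^2$. It depends continuously on $(b,\tilde b)$. If $b$ and $\tilde b$ are similar, then $\rank\mathcal A_{b,\tilde b}=\rank\mathcal A_{b,b}$, since the space splits into the spaces of jets at the zeros of $w$. The next lemma is in the spirit of Wasow's work \cite{Was} on holomorphic similarity.

\begin{lem}\label{lem:low}
Fix $n$ and $b$. Suppose that $\tilde b\to b$ in $(\mathcal X,d)$ with $\rank\mathcal A_{b,\tilde b}=\rank\mathcal A_{b,b}$. Then there are holomorphic intertwining matrices $S_0$ which tend to $I$ uniformly on $\overline{D_0'}$.
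\end{lem}

\begin{proof}
Since the rank is constant, the kernels converge. So there are matrix polynomials $S\to I$ of bounded degree such that $MS-S\tilde M$ is divisible by $w^2$. Outside the zeros of $w$, define the single-valued intertwining matrix $S_0=\sum_k\Pi_kS\tilde\Pi_k$. We have
$$
S-S_0=\sum_{k\ne l}\frac{\Pi_k(MS-S\tilde M)\tilde\Pi_l}{\mu_k-\mu_l}.
$$
Each of $\Pi_k$, $\tilde\Pi_l$, and $(\mu_k-\mu_l)^{-1}$ is $O(|w|^{-1/2})$. Hence $S_0$ has only removable singularities. On $\partial D_0'$, the multipliers are distinct, so $S_0\to I$ there. The maximum principle gives the convergence inside.
\end{proof}

\subsection{Contour integration}

Define the flow-invariant metric $d_\infty(b,\tilde b)=\sup_{t\in\mathbb R}d(b(t),\tilde b(t))$ on $\mathcal X$.

\begin{thm}\label{thm:stab}
If $\tilde b\to b$ in $(\mathcal X,d)$ through points similar to $b$, then $d_\infty(b,\tilde b)\to0$.
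\end{thm}

\begin{proof}
Fix a large $n$. For $|j|>n$, put $D_j=D_j(\frac12)$ and $D_j'=D_j(1)$. Below, the index $j$ equals $0$ or satisfies $|j|>n$. The closed discs $\overline{D_j'}$ are disjoint, and the annuli $\overline{D_j'}\setminus D_j$ lie in $\mathcal E$. Constants $C$ depend only on $\mathcal X$. We write $\eta$ for quantities that tend to zero as $\tilde b\to b$ with $n$ fixed, uniformly in $x$ and $t$. The proof has four steps.

\smallskip

\textsc{Step 1. The matrix of spectral mappings.}
On $\mathcal E$, put $S_\infty=\sum_k\Pi_k\tilde\Pi_k$. This is a holomorphic intertwining matrix with $|S_\infty-I|_\la\le C|\rho|^{-2}$. Take $S_j$ from \eqref{Sj} and from Lemma~\ref{lem:low}, and put $K_0=I$. Using Lemma~\ref{lem:Phi} for $b$ and $\tilde b$, define
$$
\mathcal P=\Phi S_\infty\tilde\Phi^{-1}\ \text{ on }\mathcal E,\qquad
\mathcal P_j=\Phi S_j\tilde\Phi^{-1}K_j^{-1}\ \text{ on }\overline{D_j'}.
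$$
These matrices are holomorphic in $\la$.

On the $j$-th annulus, $S_j^{-1}S_\infty$ commutes with $\tilde M$. So it equals $\sum_kf_k\tilde\Pi_k$, where the scalars $f_k=\tr(\tilde\Pi_kS_j^{-1}S_\infty)$ do not depend on $x$ or $t$. Consequently,
\begin{equation}\label{jump}
\mathcal P=\mathcal P_j(I+H_j),\qquad I+H_j=K_j\sum_kf_k\,\tilde\Phi\tilde\Pi_k\tilde\Phi^{-1}.
\end{equation}
By \eqref{conj}, the matrices $\tilde\Phi\tilde\Pi_k\tilde\Phi^{-1}$ are the spectral projections of $M_{\tilde b(t)}(x,\la)$. Since $\tilde b(t)\in\mathcal X$, they satisfy \eqref{as} for all $x$ and $t$. For $j\ne0$, \eqref{Sj} shows that $(f_0,f_1,f_2)=(1,e^{-i\theta_j},e^{i\theta_j})+O(j^{-1})$. For $j=0$, we have $|f_k-1|\le\eta$. Thus, on the annuli,
\begin{equation}\label{H}
|H_j|_\la\le C|j|^{-1}\quad(j\neq0),\qquad |H_0|_\la\le\eta,\qquad x,t\in\mathbb R.
\end{equation}

\textsc{Step 2. Behavior at infinity.}
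Let $P$ and $P_j$ be the first rows of $\mathcal P$ and $\mathcal P_j$. We show that, for fixed $x$ and $t$,
\begin{equation}\label{inf}
|P-e_1^T|_\la\to0,\qquad\la\to\infty,\quad\la\in\mathcal E.
\end{equation}
Normalize the Floquet solutions $Y_k(x,t)=\Phi(x,t)Y_k(0,0)$ by $\psi_k(0,0)=1$, and do the same for $\tilde Y_k$. By \eqref{as}, $S_\infty\tilde Y_k(0,0)=(1+O(\rho^{-2}))Y_k(0,0)$, with a scalar factor. Hence
$$
P\,\Theta\,(h_k+O(\rho^{-2}))=(1+O(\rho^{-2}))\,\psi_k/\tilde\psi_k,\qquad k=0,1,2.
$$
Since $e_1^Th_k=1$, it suffices to prove that $g=\log(\psi_k/\tilde\psi_k)\to0$, where $g(0,0)=0$.

The periodic functions $r=\psi_k'/\psi_k$ and $\tilde r=\tilde\psi_k'/\tilde\psi_k$ both equal $\rho\om^k+O(\rho^{-1})$. Their means are logarithms of the same number $\mu_k$, so they have a common value $\kappa$. Thus $g_x=O(\rho^{-1})$. Moreover, $(\log\psi_k)_t=r'+r^2+\frac43p$ and $\int p=\int\tilde p$. Therefore
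$$
\frac d{dt}\int_0^1g\,dx=\int_0^1\bigl((r-\kappa)^2-(\tilde r-\kappa)^2\bigr)\,dx=O(\rho^{-2}).
$$
This proves \eqref{inf}.

\smallskip

\textsc{Step 3. The linear equation.}
Apply Cauchy's formula outside the discs $D_j$, using large circles that pass between them. By \eqref{inf}, \eqref{jump}, and the analyticity of $P_j$, we get \textit{the main equation}
\begin{equation}\label{main}
P(\la)=e_1^T+\sum_j\frac1{2\pi i}\oint_{\partial D_j}\frac{P_j(\xi)H_j(\xi)}{\la-\xi}\,d\xi,\qquad\la\notin\bigcup_j\overline{D_j}.
\end{equation}
Let $\mathcal N$ be the supremum of $|P-e_1^T|_\la$ over all the circles $\partial D_j'$. It is finite by \eqref{inf}. We may assume that $|H_j|_\la\le\frac12$. Then \eqref{jump} on $\partial D_j'$ and the maximum principle for each component give $|P_j|_\xi\le C(1+\mathcal N)$ on $\partial D_j$.

Let $\la=\rho^3$ lie on one of the circles $\partial D_l'$, and let $\xi\in\partial D_j$, $j\ne0$. Passing from the norm $|\cdot|_\xi$ to $|\cdot|_\la$ costs at most a factor $C\max(1,|\rho/\rho_j|^2)$. The length of $\partial D_j$ is at most $C\rho_j^2$, and
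$$
|\la-\xi|\ge c\max(|\rho|,|\rho_j|)^2\bigl(1+\bigl||\rho|-|\rho_j|\bigr|\bigr).
$$
The term with $j=0$ contributes at most $\eta(1+\mathcal N)$. Hence \eqref{H}, \eqref{main}, and the Cauchy--Schwarz inequality yield
$$
\mathcal N\le(1+\mathcal N)\Bigl(\eta+\sup_\rho\sum_{|j|>n}\frac{C}{|j|\,(1+||\rho|-|\rho_j||)}\Bigr)\le(1+\mathcal N)(\eta+Cn^{-1/2}).
$$
For large $n$ and for $\tilde b$ close to $b$, this gives $\mathcal N\le Cn^{-1/2}+\eta$. Using \eqref{jump} on $\partial D_0'$ and the maximum principle again, we obtain
\begin{equation}\label{P0}
|P_0(x,t,0)-e_1^T|\le Cn^{-1/2}+\eta,\qquad x,t\in\mathbb R.
\end{equation}

\textsc{Step 4. Return to the coefficients.}
Suppose that the theorem is false. By compactness, there are $\tilde b_\nu\to b$ and $t_\nu$ such that $b(t_\nu)\to b_*$ and $\tilde b_\nu(t_\nu)\to\tilde b_*\ne b_*$. Let $n$ tend to infinity with $\nu$ so slowly that the right-hand side of \eqref{P0} tends to zero.

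By its definition, $\mathcal P_0(x,t_\nu,0)$ maps solutions of \eqref{sys} with $\la=0$ for $\tilde b_\nu(t_\nu)$ to solutions for $b(t_\nu)$. Let $L_*$ and $\tilde L_*$ be the operators \eqref{L} corresponding to $b_*$ and $\tilde b_*$. By \eqref{P0}, every solution of $\tilde L_*y=0$ is a uniform limit on $[0,1]$ of solutions of the equations $Ly=0$ with the coefficients $b(t_\nu)$. The fundamental systems of these equations converge to a fundamental system of $L_*y=0$. Hence $L_*$ and $\tilde L_*$ have the same three-dimensional kernel. Their difference has order at most one, so it vanishes. Thus $b_*=\tilde b_*$, a contradiction.
\end{proof}

\section{Almost periodicity}\label{sec:ap}

\subsection{Recurrent solutions}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
Necessity is clear. To prove sufficiency, let $\mathcal X$ be the hull of $a(t)$.

\smallskip

\textsc{Step 1. All points of $\mathcal X$ near $a$ are similar to $a$.}
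Take $n=n_0$. The function $b\mapsto\rank\mathcal A_{a,b}$ is lower semicontinuous, and it is constant on the orbit of $a$, which is dense in $\mathcal X$. So it does not exceed $\rank\mathcal A_{a,a}$ on $\mathcal X$, and it equals this value near $a$. For $b$ close to $a$, Lemma~\ref{lem:low} gives an invertible intertwining matrix in $D_0'$. In the discs $D_j(1)$, $|j|>n_0$, we use \eqref{Sj}. At all other points, the multipliers are distinct.

\smallskip

\textsc{Step 2. Almost periods in the weak metric.}
This step is the argument of Weil's lemma on monothetic groups \cite{Weil}. By Step~1 and Theorem~\ref{thm:stab}, a small closed $d$-ball about $a$ in $\mathcal X$ is compact in the metric $d_\infty$, and $d_\infty(a(t_\nu),a)\to0$. For a small $\eps>0$, consider
$$
\mathcal T=\{t: d_\infty(a(t),a)<\eps\}.
$$
By compactness, there are $s_1,\dots,s_m$ such that each $t\in\mathcal T$ satisfies $d_\infty(a(t),a(s_i))<\eps/2$ for some $i$. Choose $\tau=|t_\nu|>1+\max|s_i|$ with $d_\infty(a(\pm\tau),a)<\eps/2$. The invariance of $d_\infty$ gives $t-s_i\pm\tau\in\mathcal T$. So each $t\in\mathcal T$ has other points of $\mathcal T$ in $[t+1,t+2\tau]$ and in $[t-2\tau,t-1]$. Hence $\mathcal T$ meets every closed interval of length $2\tau$.

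\smallskip

\textsc{Step 3. Passage to the energy norm.}
Let $b\in\mathcal X$ be the weak limit of $a(s_\nu')$. Choose $\tau_\nu\in\mathcal T$ with $\tau_\nu-s_\nu'$ bounded and, along a subsequence, converging to some $s$. Lemma~\ref{lem:flow} gives $d(b(s),a)\le\eps$. Since $\eps$ is arbitrary, $a$ belongs to the hull of $b$. The energy is conserved and weakly lower semicontinuous, so $E(b)\le E(a)\le E(b)$.

Thus $E$ is constant on $\mathcal X$. Since $\int p^3$ is weakly continuous, weak convergence in $\mathcal X$ implies norm convergence. By compactness, $d$ and the norm are uniformly equivalent on $\mathcal X$, and the theorem follows from Step~2.
\end{proof}

\begin{prop}\label{prop:crit}
If all points of the hull of a bounded global solution are similar, then this solution is almost periodic.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:stab}, the hull is $d_\infty$-compact. So there are integers $k_\nu,l_\nu$ with $k_\nu-l_\nu\to\infty$ and $d_\infty(a(k_\nu),a(l_\nu))\to0$. Then $d(a(k_\nu-l_\nu),a)\to0$, and Theorem~\ref{thm:rec} applies.
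\end{proof}

We will use a simple fact. If $M_b(\la_*)$ is cyclic, then a cyclic vector at $\la_*$ remains cyclic nearby. Hence, near $\la_*$, the matrix $M_b(\la)$ is holomorphically similar to the companion matrix of its characteristic polynomial.

\subsection{Case $a\in\mathcal M$}

\begin{lem}\label{lem:global}
For $a\in\mathcal M$, the solution is global and bounded. All points of its hull admit a factorization \eqref{miura} with the same $\la_0$.
\end{lem}

\begin{proof}
Call two independent real solutions $y_1,y_2$ of $Ly=\la_0y$ a \textit{flag} if the shift $x\mapsto x+1$ preserves the spans of $\{y_1\}$ and $\{y_1,y_2\}$. Call the flag \textit{regular} if $y_1$ and $W=y_1y_2'-y_1'y_2$ have no zeros. The factorization \eqref{miura} gives a regular flag: take $y_1=\exp\int v_1$ and $y_2'-v_1y_2=\exp\int v_2$. Conversely, a regular flag gives \eqref{miura} with $v_1=y_1'/y_1$ and $v_3=-W'/W$.

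By \eqref{pv}, $\sum_k\int v_k^2=-4\int p$. Therefore, a regular flag satisfies
\begin{equation}\label{harn}
\min_{[0,1]}|y_1|\ge c\max_{[0,1]}|y_1|,\qquad \min_{[0,1]}|W|\ge c\max_{[0,1]}|W|,
\end{equation}
where $c>0$ depends only on the conserved quantity $\int p$.

Transport the initial flag by $\Phi(x,t,\la_0)$. By \eqref{conj}, it remains a flag. The set of times at which it is regular is open, and it is closed by \eqref{harn}. So \eqref{miura} holds as long as the solution exists. Then \eqref{pv} bounds $\|p\|_{H^{-1}}$, and
$$
\|p\|_{L_3}^3\le C\|p\|_{H^{-1}}^{5/4}\|p\|_{H^1}^{7/4}.
$$
Since $7/4<2$, the conservation of $E$ and $\int p$ bounds the solution in $\HH$.

For a weak limit of points of the orbit, choose the flags with orthonormal Cauchy data at $x=0$ and pass to a subsequence. The limit is a flag, and it is regular by \eqref{harn}.
\end{proof}

Put $\zeta=\la-\la_0$, $Z_1=y$, $Z_2=Z_1'-v_1Z_1$, and $Z_3=Z_2'-v_2Z_2$. Then $Ly=\la y$ becomes
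\begin{equation}\label{Z}
Z_k'=v_kZ_k+Z_{k+1},\qquad Z_{k+3}=\zeta Z_k,\qquad v_{k+3}=v_k.
\end{equation}
The monodromy matrix $\hat M(\zeta)$ of this system is conjugate to $M_a(\la)$ by a constant matrix. For $\zeta\ne0$, no component of a nonzero solution vanishes on an interval, and the same is true for the adjoint system.

The next lemma is a continuous counterpart of the Harnack property of dimer spectral curves \cite{KO}. Its proof uses an invariant complex cone, as in \cite{Rugh}. We need the theorem of Earle and Hamilton \cite{EH}: if a holomorphic map sends a bounded domain of $\mathbb C^2$ into a compact subset of this domain, then its iterates converge to a unique fixed point.

\begin{lem}\label{lem:PF}
Let $v_1,v_2,v_3$ be any real continuous periodic functions. For $\zeta\notin(-\infty,0]$, the matrix $\hat M(\zeta)$ has a simple eigenvalue of strictly largest modulus. For $\zeta\notin[0,\infty)$, it has a simple eigenvalue of strictly smallest modulus.
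\end{lem}

\begin{proof}
The change $Z_k(x)\mapsto(-1)^kZ_k(-x)$ replaces $\zeta$ by $-\zeta$ and inverts the multipliers. So it suffices to prove the first assertion. For $\zeta>0$, all entries of $\hat M$ are positive, and Perron's theorem applies. By conjugation, it remains to consider $\operatorname{Im}\zeta>0$.

The functions $s_{k,l}=\operatorname{Im}(\overline{Z_k}Z_l)$ satisfy $s_{k+3,l+3}=|\zeta|^2s_{k,l}$ and
\begin{align*}
s_{k,k+1}'&=(v_k+v_{k+1})s_{k,k+1}+s_{k,k+2},\\
s_{k,k+2}'&=(v_k+v_{k+2})s_{k,k+2}+s_{k+1,k+2}+\operatorname{Im}\zeta\,|Z_k|^2.
\end{align*}
This is a linear system for six functions, with nonnegative off-diagonal coefficients and a nonnegative source. Hence, if $Z\ne0$ and all six functions are nonnegative at $x=0$, then they are all positive at $x=1$.

Let $\mathcal D\subset\mathbb{CP}^2$ be the set where all six are positive. We have shown that $\hat M$ maps the compact set $\overline{\mathcal D}$ into $\mathcal D$. On $\mathcal D$, the arguments of the three ratios $r_k=Z_{k+1}/Z_k$ lie in $(0,\pi)$, and so do their pairwise sums. Since $r_1r_2r_3=\zeta$, it follows that
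$$
\mathcal D=\{(r_1,r_2):\ \arg r_1>0,\ \arg r_2>0,\ \arg r_1+\arg r_2<\arg\zeta\}.
$$
This set is connected and is contained in a product of half-planes, so it is biholomorphic to a bounded domain. The iterates of $\hat M$ therefore converge to a fixed point, locally uniformly by Montel's theorem. The derivative at this point has spectral radius less than one. Its eigenvalues are the ratios of the other two multipliers to the multiplier of the fixed point.
\end{proof}

\begin{lem}\label{lem:sim}
Two isospectral points of $\mathcal M$ with the same $\la_0$ are similar.
\end{lem}

\begin{proof}
We show that the characteristic polynomial determines the local similarity class of $\hat M$ at each point $\zeta_*$. Only multiple multipliers need attention, and then $\zeta_*$ is real by Lemma~\ref{lem:PF}. A triple multiplier can occur only at $\zeta_*=0$. There $\hat M$ is upper triangular with positive entries on and above the diagonal, so it is cyclic.

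Let $\mu_*$ be a double multiplier; it is real. Near $\zeta_*$, split off the simple multiplier and write the remaining $2\times2$ block as $\tau I+N$, with $\tr N=0$ and $N^2=\delta I$. The functions $\tau$ and $\delta$ are real and holomorphic, and they are determined by the characteristic polynomial. For non-real $\zeta$, the multipliers $\tau\pm\sqrt\delta$ have different moduli, that is, $\delta/\tau^2\notin(-\infty,0]$. If $\delta$ has a zero of order $e$ at $\zeta_*$, then the preimage of the negative half-axis under $\delta/\tau^2$ consists locally of $e$ arcs issuing from $\zeta_*$. All of them must be real. So there are two cases.

\smallskip

\textit{Case 1: $e=1$.} Then $N(\zeta_*)\ne0$, and $\hat M(\zeta_*)$ is cyclic.

\smallskip

\textit{Case 2: $e=2$ and $\delta''(\zeta_*)<0$.} Then the two multipliers are non-real on both sides of $\zeta_*$. This is impossible for $\zeta_*=0$. Indeed, the multipliers at zero are positive, so the two in question would be the two largest or the two smallest in modulus, contrary to Lemma~\ref{lem:PF} on one side of zero. Thus $\zeta_*\ne0$.

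We claim that $N(\zeta_*)=0$. Otherwise, the adjugate of $\mu_*I-\hat M(\zeta_*)$ has rank one. Replace $v_1$ by $v_1+\eps h$, where $h$ is real, continuous, and periodic. Jacobi's formula and variation of constants give, at $\eps=0$,
$$
\partial_\eps\det(\mu_*I-\hat M(\zeta_*))=-\mu_*\int_0^1hZ_1Z_1^*\,dx.
$$
Here $Z$ and $Z^*$ are nonzero real Floquet solutions of \eqref{Z} and of its adjoint. Since $Z_1Z_1^*\not\equiv0$, we can choose $h$ so that $\partial_\eps\delta(\zeta_*)<0$. For small $\eps>0$, the perturbed function $\delta$ is negative on a fixed real neighborhood of $\zeta_*$, but it still has two zeros near $\zeta_*$. These zeros are non-real, which contradicts Lemma~\ref{lem:PF} for the perturbed system. The claim is proved.

Now $N/(\zeta-\zeta_*)$ is holomorphic and has distinct eigenvalues. Hence $\hat M$ is holomorphically diagonalizable near $\zeta_*$. In both cases, the local similarity class is determined.
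\end{proof}

Theorem~\ref{thm:miura} follows from Lemmas~\ref{lem:global} and~\ref{lem:sim} and Proposition~\ref{prop:crit}.

\begin{remark}\label{rem:large}
Fix $(p,q)\in\HH$ and put $\sigma=\sqrt{2c}$. Consider \eqref{sys} for $(p-c,q)$ at $\la=0$, conjugated by $\diag(1,\sigma,\sigma^2)$. Its matrix is $\sigma$ times a constant real matrix with eigenvalues $1,0,-1$, plus a term $O(\sigma^{-1})$ in $L_1$. For large $c$, the contraction argument used for \eqref{ric} gives real Floquet solutions without zeros, with $y_1'/y_1=\sigma+O(1)$ and $y_2'/y_2=O(1)$. They form a regular flag, so $(p-c,q)\in\mathcal M$.
\end{remark}

\subsection{Case of data near a constant}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Write $p=\bar p+p_1$ and $q=\bar q+q_1$, where $\bar p$ and $\bar q$ are the conserved means. Then
$$
\int_0^1\left(q_1^2+\tfrac13p_{1,x}^2-\tfrac83\bar p\,p_1^2-\tfrac89p_1^3\right)dx
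$$
is conserved. Its quadratic part is coercive for $\bar p<\pi^2/2$, because $\int p_{1,x}^2\ge4\pi^2\int p_1^2$. So, if $a$ is close enough to $a_0=(p_0,q_0)$, the solution is global and its hull lies in any prescribed closed ball about $a_0$.

By Proposition~\ref{prop:crit}, it suffices to show that isospectral points of a small ball are similar. For large $|\la|$, the intertwining matrices are provided by Lemma~\ref{lem:as} and the construction \eqref{Sj}, with $n_0$ chosen for the unit ball about $a_0$. It remains to consider $\la$ in a fixed compact disc.

The matrix $M_{a_0}(\la)$ is the exponential of the cyclic matrix in \eqref{sys}, whose eigenvalues are the roots of $k^3+2p_0k+q_0=\la$. Hence $M_{a_0}(\la)$ is cyclic unless two roots differ by $2\pi ij$ with $j\in\mathbb Z\setminus\{0\}$. Write the roots as $\gamma\pm i\kappa$ and $-2\gamma$, so that $\kappa^2=3\gamma^2+2p_0$. At an exceptional point, $\kappa=\pi j$, and so $3\gamma^2=\pi^2j^2-2p_0>0$. Thus $\la$ is real, $\gamma$ is real and nonzero, and the third multiplier $e^{-2\gamma}$ is simple. The compact disc contains only finitely many such points.

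Near an exceptional point, $\gamma$ and $\kappa$ are real holomorphic functions of $\la$. Since $\gamma'\ne0$, we have $\kappa'=3\gamma\gamma'/\kappa\ne0$. In a real holomorphic basis,
$$
M_{a_0}=e^{-2\gamma}\oplus e^{\gamma}\exp(\kappa J).
$$
The traceless part of the second block is $fJ$, where $f=e^\gamma\sin\kappa$ has a simple zero. For points of $\HH$ close to $a_0$, we block-diagonalize the monodromy matrix as in \eqref{U}, using the spectral projection of $M_{a_0}$ in place of $\Pi_0^0$. Lemma~\ref{lem:2} then gives an invertible intertwining matrix in a fixed small disc about the exceptional point.

Outside these small discs, $M_{a_0}(\la)$ is cyclic. By compactness, so are the monodromy matrices of all points close to $a_0$. This completes the proof.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that, among bounded finite-energy solutions of the periodic good Boussinesq equation, weak recurrence is equivalent to almost periodicity in the energy norm. The underlying fact is Theorem~\ref{thm:stab}: for nearby points of a hull with similar monodromy matrices, the main equation \eqref{main} has a small kernel at all times. Global existence and almost periodicity hold on the whole range of the Miura transformation and near every constant state below the instability threshold.

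The results have the following \textbf{limits}.
\begin{enumerate}
\item We do not claim that the two explicit classes contain all almost periodic solutions.
\item Solutions that blow up, are unbounded, or are bounded but not recurrent are not described.
\item The proofs do not produce action-angle variables or the frequencies of the solutions.
\end{enumerate}

\end{document}
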